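\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\opt}{\operatorname{opt}}

\title{Fully Dynamic Bipartite Vertex Cover Below the Factor Two\\ in Polylogarithmic Worst Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well a minimum vertex cover can be approximated in a graph that undergoes edge insertions and deletions. Bhattacharya, Henzinger and Nanongkai [SODA 2017] obtained the ratio $2+\epsilon$ deterministically in $O(\log^3 n)$ worst case update time. Later work made such algorithms faster, but not more accurate. Even in bipartite graphs, where the static problem is easy, the known ways of maintaining a cover with ratio below $2$ take about $\sqrt m$ time per update, or nearly $n$ in dense graphs. Here $n$ and $m$ are the numbers of nodes and edges.

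We go below the factor two in polylogarithmic time. For every $2\le k\le\log_2 n$, we give a deterministic data structure that maintains a $(2-1/(2k^2))$-approximate minimum cost vertex cover of a bipartite graph in $m^{1/k}\cdot\poly(k,\log n)$ worst case update time, for polynomially bounded node costs. This gives the ratio $2-\Omega((\log\log n/\log n)^2)$ in polylogarithmic time, and the ratio $2-\delta$ in $n^{O(\sqrt\delta)}$ time for every small constant $\delta$. The same bounds hold for fractional vertex cover in general graphs.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A vertex cover of a graph is a set of nodes that touches every edge. In the dynamic version of the problem, edges are inserted and deleted one at a time, and we must keep a cheap cover of the current graph. The time spent on one insertion or deletion is the \emph{update time}. A bound on it is \emph{worst case} if it holds for each update, and \emph{amortised} if it holds on average. We write $n$ for the number of nodes and $m\le n^2$ for an upper bound on the number of edges.

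For ratios of at least $2$, the problem is well understood. Following Onak and Rubinfeld~\cite{OR10}, randomised algorithms reached the ratio $2$ in logarithmic and then constant amortised time~\cite{BGS11,Sol16}. Deterministic algorithms reached the ratio $2+\epsilon$ with the same amortised bounds~\cite{BHI15,BK19}. Bhattacharya, Henzinger and Nanongkai~\cite{BHN17} obtained $2+\epsilon$ deterministically in $O(\log^3 n)$ worst case time, and a polylogarithmic worst case bound is also known with node costs~\cite{BHNW21}.

In general graphs, the Unique Games Conjecture rules out any constant ratio below $2$~\cite{KR08}. This obstacle is absent in bipartite graphs, and it is absent for fractional covers. Yet the factor two has been a barrier in these settings as well. One can get a $(1+\epsilon)$-approximate bipartite cover by periodic recomputation in the manner of Gupta and Peng~\cite{GP13}, at a cost of about $\sqrt m$ per update. Liu~\cite{Liu24} obtained the update time $n/2^{\Omega(\sqrt{\log n})}$, and showed that $n^{1-\Omega(1)}\poly(1/\epsilon)$ would refute the online matrix-vector conjecture. To the best of our knowledge, nothing faster was known for any ratio below $2$.

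More is known about two neighbouring problems. The \emph{size} of a maximum matching, which in a bipartite graph is the size of a minimum cover, can be approximated better than $2$. This is possible deterministically in arbitrarily small polynomial time~\cite{BHN16}, and with randomisation in polylogarithmic time~\cite{Beh23,BKSW23,ABR24}. These algorithms return a number and not a cover. A \emph{matching} with a constant ratio below $2$ can also be kept in arbitrarily small polynomial time~\cite{BLM20,BKh22}. The general trade-off of Behnezhad and Khanna~\cite{BKh22} gives the ratio $2-2^{-O(k)}$ in about $n^{1/k}$ time. A gap that decays exponentially in $k$ is smaller than any inverse polylogarithm once $n^{1/k}$ is polylogarithmic.

\paragraph{Our result.}
We maintain the cover itself, and our gap decays only quadratically in $k$. Each node $v$ has a fixed integer cost $c_v\in[1,C]$, and the graph is initially empty. A \emph{fractional cover} is a vector $z\ge0$ with $z_u+z_v\ge1$ for each edge $(u,v)$. Its cost is $\sum_v c_vz_v$.

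\begin{theorem}
\label{th:main}
For every integer $2\le k\le\log_2 n$, there is a deterministic algorithm with worst case update time $m^{1/k}\cdot\poly(k)\cdot\log^2(nC)$ that maintains the following.
\begin{enumerate}
\item[(a)] In a bipartite graph with a fixed, given bipartition: a vertex cover whose cost is at most $2-1/(2k^2)$ times the minimum.
\item[(b)] In an arbitrary graph: a fractional cover whose cost is at most $2-1/(2k^2)$ times the minimum cost of a fractional cover.
\end{enumerate}
The cover in (a) is stored, together with its cost, as $k$ disjoint linked lists. Whether a given node is in the cover, or its value in (b), can be found in $O(k)$ time.
\end{theorem}

Choosing $k=\Theta(\log n/\log\log n)$ and $k=\Theta(1/\sqrt\delta)$ gives the two ends of the trade-off.

\begin{corollary}
\label{cor:main}
Let $C\le\poly(n)$. For both problems, the ratio $2-\Omega((\log\log n/\log n)^2)$ can be maintained deterministically in $\poly(\log n)$ worst case update time. For every constant $0<\delta\le1/8$, the ratio $2-\delta$ can be maintained deterministically in $n^{O(\sqrt\delta)}$ worst case update time.
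\end{corollary}

An update may replace one of the $k$ lists by another list that was prepared in the background. Something of this kind is unavoidable. In Section~\ref{sec:recourse} we show that every $(2-\delta)$-approximate cover must sometimes change by $\Omega(\delta n)$ nodes in a single update. So the factor two is a true barrier for algorithms that, like the one in~\cite{BHN17}, edit the cover node by node in worst case time.

Our theorem has two limits. It does not give a \emph{constant} gap below $2$ in polylogarithmic time, and this question remains open. It also does not give an integral cover below $2$ in general graphs.

\paragraph{Earlier ideas that we use.}
Constraints on the sum of the degrees of an edge's endpoints, and local search for them, come from the edge degree constrained subgraphs of Bernstein and Stein~\cite{BS15}. Stacking several such subgraphs is the idea of Behnezhad and Khanna~\cite{BKh22}, whose hierarchy is the closest relative of ours. Stopping the local search after a quiet pass follows Kiss~\cite{Kiss22}. Convex prices and threshold rounding are familiar from online allocation and online vertex cover~\cite{FN21,WW15}. Edges that arrive in $k$ batches were studied by Lee and Singla~\cite{LS17} for matching, and by Derakhshan, Ghasemi and Rajaraman~\cite{DGR25} for vertex cover in a communication model. Both obtain a gap that is exponentially small in $k$. The main new ingredient here is the choice and analysis of a slightly convex price function, which makes the gap polynomial. We combine it with a schedule that keeps the hierarchy valid in worst case time.

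\section{A high level overview of our algorithm}
\label{sec:overview}

We describe the ideas for unit costs.

\paragraph{Loads and prices.}
We keep a fractional matching $x$ of total weight $|x|$. The \emph{load} $\ell_v\in[0,1]$ of a node is the weight of its incident edges. Its \emph{price} is $y_v=h(\ell_v)$, for an increasing function $h$ with $h(0)=0$ and $h(1)=1$. We want the prices to form a fractional cover. In a bipartite graph, a fractional cover can be rounded by thresholds without loss. So our task is to make $\sum_vy_v$ smaller than $2|x|$.

\paragraph{Batches.}
Suppose that the edges come in $k$ batches, and that weights given in one batch can never be changed afterwards. In each batch we put weight on the new edges until they all satisfy $y_u+y_v\ge1$. We balance these weights so that the edges that receive weight satisfy $y_u+y_v\le1$ at the end of the batch.

With the linear price $h(\ell)=\ell$ we get $\sum_vy_v=2|x|$, which is of no use. We bend the price a little:
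\[
h(\ell)=(1-w)\ell+w\ell^2,\qquad w=1/k.
\]
This has a cost and a benefit. The cost is that one unit of weight on an edge now raises the total price at the rate $h'(\ell_u)+h'(\ell_v)$, which may exceed $2$. When $y_u+y_v\le1$, however, this rate is at most $2+w^2$. So the cost is of second order in $w$.

The benefit is that a load which grows by $d$ in one batch raises the price by $wd^2$ less than the rate at the end of the batch suggests. A node reaches its load in at most $k$ jumps, so it saves at least $w\ell_v^2/k$ in total. Nodes with small loads save little in this way, but their prices are already below their loads. Altogether we gain about $2w/k$ and lose $w^2$, for a net gain of about $1/k^2$.

\paragraph{From batches to updates.}
Our batches are $k$ \emph{layers}, which are recomputed at geometrically increasing frequencies. A layer that must survive $T$ updates limits the weight of each edge by a cap $\lambda$. It passes the edges that reach the cap on to the next layer, which also receives the recently inserted edges.

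We choose the smallest cap for which only about $T/\gamma$ edges are passed on, where $\gamma$ is a small parameter. This keeps the input of the next layer small. It also makes deletions harmless. With the cap $\lambda/2$, more than $T/\gamma$ edges would have been full, so the optimum is $\Omega(\lambda T/\gamma)$. The weight $\lambda T$ that deletions can remove is only an $O(\gamma)$ fraction of this. We never need an estimate of the optimum.

\paragraph{The algorithm in a nutshell.}
Let $B\approx m^{1/k}$. Layer $i$ is rebuilt in the background once every $B^{k-i}$ updates, on top of the latest finished copy of layer $i-1$. Its input has about $B^{k-i+1}$ edges, and it is built in near-linear time. The last layer is rebuilt after every update and passes nothing on. Hence every edge is covered at all times, and each layer costs about $B$ per update.

\section{Preliminaries}
\label{sec:prelim}

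We use the word RAM with words of $\Theta(\log(nC))$ bits. Let $\gamma$ be the largest power of two that is at most $1/(256k^3)$, and set
\begin{equation}
\label{eq:param}
w=1/k,\qquad h(\ell)=(1-w)\ell+w\ell^2,\qquad \rho=2+w^2 .
\end{equation}
Note that $h(0)=0$, $h(1)=1$, and $0<h'\le3/2$ on $[0,1]$.

For nonnegative edge weights $x$, write $|x|=\sum_ex_e$ and $x(v)=\sum_{e\ni v}x_e$. Let $\nu(G)$ be the maximum of $|x|$ over all weights on the edges of $G$ with $x(v)\le c_v$ for every node $v$. By weak duality, every fractional or integral cover of $G$ costs at least $\nu(G)$. When $G$ has no edge, we output the empty cover. So we may assume that $\nu(G)\ge1$.

An edge that is deleted and later inserted again counts as a new edge. The object that we maintain is defined below.

\begin{definition}
\label{def:stack}
Let $x^1,\dots,x^k$ be nonnegative weights on present and deleted edges, and let $x=\sum_ix^i$. Define the loads $\ell^i_v=\sum_{j\le i}x^j(v)/c_v$ and the prices $y_v=h(\ell_v^k)$. The sequence is a \emph{nice stack} for the current graph $G$ if the following conditions hold.
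\begin{enumerate}
\item $\ell^k_v\le1$ for every node $v$.
\item $y_u+y_v\ge1-\gamma$ for every edge $(u,v)$ of $G$.
\item $\sum_vx^i(v)\,h'(\ell^i_v)\le(\rho+2\gamma)\,|x^i|$ for every $i$.
\item The deleted edges have total weight at most $16k\gamma\,\nu(G)$ under $x$.
\end{enumerate}
\end{definition}

The next lemma is the source of the improvement over the factor two.

\begin{lemma}
\label{lm:gain}
In a nice stack, $\displaystyle\sum_vc_vy_v\le\Big(2-\frac1{k(k+1)}+2\gamma\Big)|x|$.
\end{lemma}

\begin{proof}
Let $Y=\sum_vc_vy_v$ and $Q=\sum_vc_v(\ell^k_v)^2$. Since $\sum_vc_v\ell_v^k=2|x|$, the definition of $h$ gives
\begin{equation}
\label{eq:first}
Y=2(1-w)|x|+wQ .
\end{equation}
Put $\ell_v^0=0$ and $d^i_v=\ell_v^i-\ell_v^{i-1}=x^i(v)/c_v$. As $h$ is quadratic, we have
\[
h(\ell^i_v)-h(\ell^{i-1}_v)=d^i_v\,h'(\ell_v^i)-w\,(d_v^i)^2 .
\]
Multiply by $c_v$, and sum over all $v$ and $i$. Condition (3) bounds the first term. For the second term, the Cauchy--Schwarz inequality gives $\sum_i(d_v^i)^2\ge(\ell_v^k)^2/k$. Thus
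\begin{equation}
\label{eq:second}
Y\le(\rho+2\gamma)|x|-wQ/k .
\end{equation}
Adding \eqref{eq:first} to $k$ times \eqref{eq:second} removes $Q$. With $w=1/k$, we get
\[
(k+1)Y\le\big(k\rho+2k\gamma+2-2w\big)|x|=\big(2(k+1)-1/k+2k\gamma\big)|x| .
\]
Dividing by $k+1$ proves the lemma.
\end{proof}

If the graph is bipartite with sides $L$ and $R$, we define for each integer $1\le j\le1/\gamma-2$ the set
\begin{equation}
\label{eq:threshold}
U_j=\{u\in L: y_u\ge j\gamma\}\ \cup\ \{v\in R: y_v\ge1-\gamma-j\gamma\}.
\end{equation}

\begin{lemma}
\label{lm:cover}
Given a nice stack, $y/(1-\gamma)$ is a fractional cover of cost at most $(2-1/(2k^2))\,\nu(G)$. If $G$ is bipartite, then every $U_j$ is a vertex cover, and the cheapest of them obeys the same bound.
\end{lemma}

\begin{proof}
By condition (2), $y/(1-\gamma)$ is a fractional cover. Consider an edge $(u,v)$ with $u\in L$. If $y_u<j\gamma$, then $y_v>1-\gamma-j\gamma$. So $U_j$ is a cover.

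As $j$ varies, the thresholds on either side range over distinct positive multiples of $\gamma$. Hence a node $v$ lies in at most $y_v/\gamma$ of the $1/\gamma-2$ sets. The cheapest set therefore costs at most $Y/(1-2\gamma)$, where $Y=\sum_vc_vy_v$. This quantity also bounds the cost of the fractional cover.

By condition (1), the restriction of $x$ to the present edges has weight at most $\nu(G)$. Condition (4) then gives $|x|\le(1+16k\gamma)\nu(G)$. For $k\ge2$ and our choice of $\gamma$, we have $(1+16k\gamma)/(1-2\gamma)\le1+18k\gamma$ and $1/(k(k+1))\ge2/(3k^2)$. By Lemma~\ref{lm:gain},
\[
\frac{Y}{(1-2\gamma)\,\nu(G)}\le\Big(2-\frac2{3k^2}+2\gamma\Big)(1+18k\gamma)\le2-\frac2{3k^2}+37k\gamma\le2-\frac1{2k^2}.\qedhere
\]
\end{proof}

It remains to maintain a nice stack, along with the sets $U_j$ and their costs.

\section{Some basic subroutines}
\label{sec:sub}

We may assume that $m\ge2$. Define
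\begin{equation}
\label{eq:times}
B=\lceil m^{1/k}\rceil,\qquad T_i=B^{k-i}\quad(0\le i\le k).
\end{equation}
Then $B\ge2$, $T_k=1$, and $m\le T_0\le2^km\le n^3$. Let $\lambda_{\min}$ be the largest power of two that is at most $\gamma/T_1$. Let $\lambda_{\max}$ be the smallest power of two that exceeds $C$. A \emph{cap} is a power of two between these values. There are $O(\log(nC))$ caps.

\subsection{The subroutine BALANCE$(F,b,\lambda)$.}

The input is a set of edges $F$, base loads $b_v\in[0,1]$, and a cap $\lambda$. The subroutine computes weights $0\le x_e\le\lambda$ on $F$. Within this subsection we write
\[
\ell_v=b_v+x(v)/c_v,\qquad y_v=h(\ell_v),
\]
always for the current value of $x$.

The \emph{step} $\delta_e$ of an edge $e=(u,v)$ is the largest power of two that is at most $\min\{\lambda,\ \gamma c_u/8,\ \gamma c_v/8\}$. It divides $\lambda$. A change of $x_e$ by one step changes the load of each endpoint by at most $\gamma/8$. The subroutine is given in Figure~\ref{fig:balance}. We call an edge \emph{full} if $x_e=\lambda$ in the output.

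\begin{figure}[htbp]
\centerline{\framebox{
\begin{minipage}{5.5in}
\begin{tabbing}
01. \ \= $x\leftarrow0$\\
02. \> {\sc Repeat}\\
03. \> \qquad\= {\sc For} each $e=(u,v)\in F$ \qquad // lowering pass\\
04. \> \> \qquad {\sc While} $x_e>0$ and $y_u+y_v>1$: \ $x_e\leftarrow x_e-\delta_e$\\
05. \> \> {\sc For} each $e=(u,v)\in F$ \qquad // raising pass\\
06. \> \> \qquad {\sc While} $x_e<\lambda$ and $y_u+y_v<1-\gamma$: \ $x_e\leftarrow x_e+\delta_e$\\
07. \> {\sc Until} the last raising pass added total weight at most $\gamma|x|$\\
08. \> RETURN $x$
\end{tabbing}
\end{minipage}}}
\caption{\label{fig:balance} BALANCE$(F,b,\lambda)$.}
\end{figure}

\begin{lemma}
\label{lm:balance}
The subroutine BALANCE$(F,b,\lambda)$ takes $O((|F|+1)\,\gamma^{-3}\log(nC))$ time. Its output has these properties.
\begin{enumerate}
\item[(i)] $\ell_v\le1$ for every node $v$.
\item[(ii)] Every edge $(u,v)\in F$ that is not full satisfies $y_u+y_v\ge1-\gamma$.
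\item[(iii)] $\sum_vx(v)\,h'(\ell_v)\le(\rho+2\gamma)|x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Property (i).} The load of $v$ rises only when $y_v<1-\gamma$. As $h(1)=1$ and $h'\le3/2$, we then have $\ell_v<1-2\gamma/3$. One step adds at most $\gamma/8$. So (i) holds throughout the execution.

\smallskip\noindent
\emph{Property (ii).} An edge that is not full satisfies the inequality when the last raising pass leaves it. Prices only rise afterwards.

\smallskip\noindent
\emph{Property (iii).} Let $\hat\ell$ be the loads just before the last raising pass. We claim that every edge $e=(u,v)$ with $x_e>0$ in the output satisfies
\begin{equation}
\label{eq:tight}
h(\hat\ell_u)+h(\hat\ell_v)\le1 .
\end{equation}
Suppose that $e$ had positive weight after the last lowering pass. Then $y_u+y_v\le1$ held when this pass left $e$, and the rest of the pass only lowered prices. Otherwise $e$ was raised in the last raising pass. At that moment $y_u+y_v<1$, and the loads were at least $\hat\ell$. This proves \eqref{eq:tight}.

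Expanding the square shows that $h'(\ell)^2=(1-w)^2+4w\,h(\ell)$ for all $\ell$. So \eqref{eq:tight} gives
\[
h'(\hat\ell_u)^2+h'(\hat\ell_v)^2\le2(1-w)^2+4w=2(1+w^2).
\]
It follows that $h'(\hat\ell_u)+h'(\hat\ell_v)\le2\sqrt{1+w^2}\le\rho$. Multiplying by $x_e$ and summing over the edges, we get
\[
\sum_vx(v)\,h'(\hat\ell_v)\le\rho|x| .
\]
Next, we have $x(v)\le c_v$ by (i), and the last raising pass added at most $\gamma|x|$. Hence
\[
\sum_vx(v)\big(h'(\ell_v)-h'(\hat\ell_v)\big)\le2w\sum_vc_v(\ell_v-\hat\ell_v)\le4w\gamma|x|\le2\gamma|x| .
\]
The last two displays imply (iii).

\smallskip\noindent
\emph{Running time.} Consider the potential
\[
\Psi=(1-\gamma/2)\,|x|-\sum_vc_v\int_{b_v}^{\ell_v}h(s)\,ds .
\]
It starts at zero and never exceeds $|x|$. During one step on an edge $e=(u,v)$, the sum $y_u+y_v$ moves by at most $2\cdot\frac32\cdot\frac\gamma8=\frac{3\gamma}8$. In a raising step the sum thus stays below $1-5\gamma/8$, and in a lowering step it stays above $1-3\gamma/8$. The derivative of $\Psi$ with respect to $x_e$ is $1-\gamma/2-y_u-y_v$. So either kind of step increases $\Psi$ by at least $\gamma\delta_e/8$.

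Let $Z$ be the sum of the sizes of all steps made so far. We have shown that $Z\le8|x|/\gamma\le8nC/\gamma$ at all times. Consider an iteration of the {\sc Repeat} loop other than the last. It adds weight more than $\gamma|x|\ge\gamma^2Z/8$, where $x$ and $Z$ are taken at its end. So it multiplies $Z$ by at least $1/(1-\gamma^2/8)$. After the first such iteration, $Z$ is at least the smallest step, which is $1/\poly(n)$. Hence there are $O(\gamma^{-2}\log(nC))$ iterations.

Finally, $x_e\le\min\{\lambda,c_u,c_v\}\le16\delta_e/\gamma$. So a pass makes $O(1/\gamma)$ steps on each edge. All numbers involved are rationals with $O(\log(nC))$ bits, and thus a step takes constant time.
\end{proof}

\subsection{The subroutine BUILD-LAYER$(i,t)$.}
\label{sub:layer}

Let $E_t$ be the set of edges present after the $t$-th update. A \emph{layer} has a \emph{rank} $i\in[1,k]$, a \emph{timestamp} $t$, a cap, and weights on edges of $E_t$. If $i\ge2$, it also has a \emph{parent}, which is a layer of rank $i-1$ with some timestamp $t'\le t$. The \emph{load of $v$ at a layer} is the sum of $x(v)/c_v$ over the weights $x$ of the layer and of its ancestors. Prices at a layer are obtained by applying $h$ to these loads.

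Given the parent, the subroutine builds the layer in three steps.

\begin{enumerate}
\item \emph{Collect the input.} If $i=1$, let $F=E_t$ and $b=0$. If $i\ge2$, let $F$ consist of those edges of $E_t$ that are full in the parent or were inserted after update $t'$. In this case let $b$ be the loads at the parent.
\item \emph{Choose the cap.} If $i=k$, take $\lambda=\lambda_{\max}$. If $i<k$, call BALANCE$(F,b,\lambda)$ for every cap, and take the smallest $\lambda$ that yields at most $T_i/\gamma$ full edges. The weights of the layer are the output of BALANCE for the chosen cap.
\item \emph{Record the result.} Store the list of full edges, and store the values $x(v)$ in an array indexed by the nodes. In the bipartite case, let $U_j$ be defined by \eqref{eq:threshold} from the prices at this layer. For each $j$, store the cost of $U_j$, and the list of nodes that belong to $U_j$ at this layer but not at its parent. For $i=1$, this list is all of $U_j$.
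\end{enumerate}

By Lemma~\ref{lm:balance}(i), all loads stay in $[0,1]$, so the calls to BALANCE are legal. The same property gives $x_e\le C<\lambda_{\max}$. Thus the cap $\lambda_{\max}$ never yields a full edge. This shows that step~2 always finds a cap, and that a layer of rank $k$ has no full edge.

Prices only grow from a parent to its child. So $U_j$ at a layer is the disjoint union of the lists stored for $j$ by that layer and its ancestors.

\section{Handling the insertion or deletion of an edge}
\label{sec:update}

Initially there is one layer of each rank, with timestamp $0$ and zero weights, and these layers count as finished. When the $t$-th update arrives, we append it to a log and record in the affected edge its time of insertion or deletion. Then we perform the following for $i=1,\dots,k$, in this order.

\begin{itemize}
\item If $T_i$ divides $t$, start BUILD-LAYER$(i,t)$. For $i\ge2$, its parent is the most recently finished layer of rank $i-1$.
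\item Advance the running construction of rank $i$ by a fixed amount of work. This amount is chosen so that a construction started at update $t$ is complete by update $t+T_i-1$. The layer is declared finished at exactly that update.
\end{itemize}

Since $T_k=1$, each update produces a finished layer of rank $k$ with timestamp $t$. This layer and its ancestors form the \emph{current stack}. In the bipartite case we pick the index $j$ for which $U_j$ is cheapest at this layer, and we output pointers to the $k$ lists that make up $U_j$. A query about a node $v$ is answered by adding up $k$ array entries and computing $y_v$.

\paragraph{Analysis of our algorithm.}
We prove two theorems, in Sections~\ref{sec:correct} and~\ref{sec:time}.

\begin{theorem}
\label{th:correct}
After every update that leaves the graph nonempty, the weights of the layers in the current stack form a nice stack.
\end{theorem}

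\begin{theorem}
\label{th:time}
The algorithm spends $m^{1/k}\cdot\poly(k)\cdot\log^2(nC)$ time on each update.
\end{theorem}

Together with Lemma~\ref{lm:cover}, they imply Theorem~\ref{th:main}. Both proofs use the following bound on the age of a layer.

\begin{claim}
\label{cl:age}
The timestamps of a layer of rank $i\ge2$ and of its parent differ by less than $2T_{i-1}$. Moreover, suppose that during update $t$ a layer of rank $i$ lies in the current stack, or is an ancestor of a layer under construction. Then its timestamp is greater than $t-4T_i$.
\end{claim}

\begin{proof}
A layer of rank $i-1$ with timestamp $t'$ is the most recently finished one only until update $t'+2T_{i-1}-2$. This gives the first statement. A layer of rank $r$ is under construction during update $t$ only if its timestamp is greater than $t-T_r$. The last layer of the current stack has timestamp $t$. Following parents, we see that the age in question is less than $2(T_i+T_{i+1}+\dots+T_k)$. This is less than $4T_i$, because $B\ge2$.
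\end{proof}

\section{Proof of Theorem~\ref{th:correct}}
\label{sec:correct}

Fix an update $t$, and let $G=(V,E_t)$. Let the layer of rank $i$ in the current stack have weights $x^i$, cap $\lambda_i$ and timestamp $t_i$. Thus $t_1\le\dots\le t_k=t$. The loads at this layer are the numbers $\ell^i_v$ of Definition~\ref{def:stack}. So conditions (1) and (3) are properties (i) and (iii) of Lemma~\ref{lm:balance}. They hold trivially for the initial layers. We verify the other two conditions.

\subsection{Condition (2): every edge is covered.}

\begin{claim}
\label{cl:covered}
For each $i$, every edge $(u,v)\in E_{t_i}$ is full in layer $i$ or satisfies $h(\ell^i_u)+h(\ell^i_v)\ge1-\gamma$.
\end{claim}

\begin{proof}
We use induction on $i$. If the edge is in the input $F$ of layer $i$, the claim is Lemma~\ref{lm:balance}(ii). This is always the case for $i=1$.

Otherwise the edge was inserted no later than update $t_{i-1}$, and it is not full in layer $i-1$. It is present after update $t_i\ge t_{i-1}$, so it belongs to $E_{t_{i-1}}$. By induction it satisfies the inequality for the loads $\ell^{i-1}$. Since $\ell^i\ge\ell^{i-1}$ and $h$ is increasing, it also satisfies the inequality for $\ell^i$.
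\end{proof}

Layer $k$ has timestamp $t$ and no full edge. So the case $i=k$ of Claim~\ref{cl:covered} is condition (2).

\subsection{Condition (4): deleted edges carry little weight.}

\begin{claim}
\label{cl:damage}
For each $i$, the deleted edges have total weight at most $16\gamma\,\nu(G)$ under $x^i$.
\end{claim}

\begin{proof}
The weights $x^i$ are supported on $E_{t_i}$. There is nothing to prove if $i=k$ or $t_i=0$. In the remaining cases, Claim~\ref{cl:age} shows that fewer than $4T_i$ edges of $E_{t_i}$ have been deleted. Their weight is therefore at most $4T_i\lambda_i$. We distinguish two cases.

\smallskip\noindent
\emph{Case 1.} $\lambda_i=\lambda_{\min}$. Then $4T_i\lambda_i\le4\gamma\le4\gamma\,\nu(G)$.

\smallskip\noindent
\emph{Case 2.} $\lambda_i>\lambda_{\min}$. Then the call to BALANCE with the cap $\lambda_i/2$ returned weights $x'$ with more than $T_i/\gamma$ full edges. By Lemma~\ref{lm:balance}(i), we have $x'(v)\le c_v$ for all $v$. At least $T_i/\gamma-4T_i\ge T_i/(2\gamma)$ of these full edges are still present. Restricting $x'$ to them shows that
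\[
\nu(G)\ge\frac{T_i}{2\gamma}\cdot\frac{\lambda_i}2 .
\]
Hence $4T_i\lambda_i\le16\gamma\,\nu(G)$.
\end{proof}

Summing Claim~\ref{cl:damage} over the $k$ layers gives condition (4). This proves Theorem~\ref{th:correct}.

\section{Proof of Theorem~\ref{th:time}}
\label{sec:time}

\begin{claim}
\label{cl:input}
The input $F$ of a layer of rank $i$ has $O(BT_i/\gamma)$ edges. It can be listed, together with the base loads of its endpoints, in $O(kBT_i/\gamma)$ time.
\end{claim}

\begin{proof}
For $i=1$ we have $|F|\le m\le BT_1$. We keep a second copy of the edge set, which only the constructions of rank $1$ modify. The construction with timestamp $t$ first applies to this copy the $T_1$ logged updates that end with update $t$. The copy then equals $E_t$, and it stays fixed until the construction ends.

For $i\ge2$, the parent has at most $T_{i-1}/\gamma$ full edges. By Claim~\ref{cl:age}, fewer than $2T_{i-1}$ updates lie between the two timestamps, and we read them from the log. We drop every edge whose recorded time of deletion is at most $t$. Updates after $t$ do not affect this test. A base load is read from the arrays of the ancestors in $O(k)$ time. Since $T_{i-1}=BT_i$, the claim follows.
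\end{proof}

Step~2 of BUILD-LAYER makes $O(\log(nC))$ calls to BALANCE. By Lemma~\ref{lm:balance} and Claim~\ref{cl:input}, they take $O(BT_i\gamma^{-4}\log^2(nC))$ time in total.

In step~3, only the endpoints of $F$ have different prices at the layer and at its parent. So the lists and costs for all $j$ are obtained from the parent's costs in $O((|F|+1)/\gamma)$ time.

A construction of rank $i$ is spread over $T_i$ updates. Hence it needs $O(B\gamma^{-4}\log^2(nC))$ time per update.

By Claim~\ref{cl:age}, a layer of rank $i$ is no longer needed $4T_i$ updates after its timestamp. During the next $T_i$ updates we free its lists and reset the array entries that it wrote. Thus $O(1)$ arrays per rank suffice, and they are allocated once at the start in $O(kn)$ time. Log entries and deleted edges are discarded $6T_1$ updates after the event.

Finding the updated edge in a balanced search tree takes $O(\log n)$ time. Selecting the cheapest $U_j$ and its $k$ lists takes $O(1/\gamma+k)$ time. Summing over the $k$ ranks, an update takes $O(kB\gamma^{-4}\log^2(nC))$ time. As $B\le2m^{1/k}$ and $1/\gamma=O(k^3)$, this proves Theorem~\ref{th:time}.

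\section{The number of changes to the cover}
\label{sec:recourse}

We finish by explaining why our algorithm exchanges whole lists.

\begin{proposition}
\label{prop:recourse}
For every $N\ge1$ and $\delta>0$, there is a sequence of updates to a bipartite graph with $4N$ nodes of unit cost with the following property. If a $(2-\delta)$-approximate vertex cover is kept after every update, then some single update adds at least $\delta N$ nodes to the cover.
\end{proposition}

\begin{proof}
First build a complete bipartite graph between two sets $A$ and $A'$ of $N$ nodes each. Attach a pendant edge to every node of $A$. Delete these pendant edges, and then attach a pendant edge to every node of $A'$.

Once the complete bipartite graph is present, the optimum is always $N$. Every cover then contains all of $A$ or all of $A'$. A cover of size less than $2N$ cannot contain both.

When all pendant edges at $A$ are present, a cover that contains $A'$ needs $N$ further nodes. So at that time the maintained cover contains $A$. By symmetry, it contains $A'$ at the end. Some update therefore turns a cover that contains $A$ into one that contains $A'$. Just before this update, the cover has at most $(2-\delta)N-N$ nodes of $A'$. So the update adds at least $\delta N$ nodes.
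\end{proof}

On average, few changes are enough. For unit costs, copy the cover of Theorem~\ref{th:main}(a) into a plain array, and let $s$ be its size. During the next $\lfloor s/(40k^2)\rfloor$ updates, add one endpoint of each inserted edge to the copy. At the following update, copy the cover again. Since an update changes the optimum by at most one, the copy is always $(2-1/(3k^2))$-approximate. It costs $O(k^2)$ amortised time and $O(k^2)$ amortised changes per update.

\end{document}
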